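\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Haus}{\mathcal{H}^{n-1}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PV}{\mathrm{P.V.}}
\newcommand{\dd}{\mathop{}\!d}

\begin{document}

\title[Nonlocal Brunn--Minkowski inequalities and overdetermined problems]{Brunn--Minkowski inequalities \\ for the fractional torsion and perimeter \\ and Lipschitz stability for overdetermined \\ nonlocal problems without symmetry}
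\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R11, 35N25, 52A40, 60G52}

\begin{abstract}
We prove the Brunn--Minkowski inequality for the fractional torsional rigidity and, among convex sets, for the fractional perimeter. Both results hold in every dimension, for every fractional order and for anisotropic kernels. Equality forces the sets to be convex and homothetic.

We deduce that the overdetermined problem in which the fractional normal derivative of the torsion function is prescribed through the Gauss map is well posed among convex sets. Every admissible datum determines exactly one domain up to translations, and the domain depends on the datum with the optimal stability exponent~$1$. We also obtain uniqueness in the analogous problem for the nonlocal mean curvature, which is a case of the chord Minkowski problem. The proofs use no reflections.
\end{abstract}

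\maketitle

\section{Introduction and main results}

\subsection{Overdetermined problems with and without symmetry}
An overdetermined problem asks to what extent a domain is identified by an additional condition on the solution of a boundary value problem. In Serrin's theorem~\cite{Ser71} the solution is the torsion function, the condition is that its normal derivative be constant, and the domain is a ball. When the prescribed quantity is not constant, there is no symmetry to be found, and one asks whether the datum still determines the domain. The work most relevant to us falls into three groups.

\begin{itemize}
\item \emph{Nonlocal problems with constant data:} Balls are characterized by a constant fractional normal derivative of the torsion function~\cite{FJ15}, by a level surface parallel to the boundary~\cite{CDPPV23}, and by constant nonlocal mean curvature~\cite{CFSW18,CFMN18}. Our starting point is the paper~\cite{DPTV24} of Dipierro, Poggesi, Thompson and Valdinoci. They prove H\"older stability for the parallel surface problem, show with ellipsoids that the exponent cannot exceed~$1$, and ask whether this value is reached; see also~\cite{DPTV26}. These results rest on the method of moving planes, which requires the operator and the datum to be invariant under reflections.

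\item \emph{Local problems with arbitrary data:} The model is Minkowski's theorem that a convex body is determined by its Gauss curvature, given as a function of the normal. Jerison~\cite{Jer96} solved the corresponding overdetermined problem for the capacitary potential, and Colesanti and Fimiani~\cite{CF10} did so for the torsion function; see also~\cite{Fra12}. Here uniqueness comes from inequalities of Brunn--Minkowski type, due to Borell~\cite{Bor83,Bor85}, and from their equality cases~\cite{CJL96,Col05}.

\item \emph{Nonlocal problems in convex sets:} Novaga and Ruffini~\cite{NR15} proved a Brunn--Minkowski inequality for the capacity associated with~$(-\Delta)^{1/2}$. Kulczycki~\cite{Kul17} proved that the torsion function of this operator is concave in planar convex domains. Lutwak, Xi, Yang and Zhang~\cite{LXYZ24} solved the existence part of the Minkowski problem for chord integrals, a family that contains the fractional perimeters of convex bodies, and left uniqueness open.
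\end{itemize}

To our knowledge, the Brunn--Minkowski inequality was not known for the energies behind the problems in the first group, namely the fractional torsional rigidity of general order and the fractional perimeter. We prove it for both, and use it to obtain rigidity and stability for arbitrary data.

\subsection{The nonlocal Brunn--Minkowski inequalities}
Throughout, $n\ge2$ and $a:\Sph\to(0,+\infty)$ is an even Borel function lying between two positive constants. For $s\in(0,1)$, let
\[
Lu(x):=\PV\int_{\R^n}\big(u(x)-u(x+z)\big)k(z)\dd z,\qquad k(z):=\frac{a(z/|z|)}{|z|^{n+2s}}.
\]
A suitable constant~$a$ gives $L=(-\Delta)^s$. The torsion function~$u_\Omega$ of a bounded open set~$\Omega$ is the weak solution of
\begin{equation}\label{torsion}
Lu=1\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^n\setminus\Omega,
\end{equation}
and the torsional rigidity is $\T(\Omega):=\int_\Omega u_\Omega\dd x$. We write $\Omega_0+\Omega_1$ for the Minkowski sum. Two sets are \emph{homothetic} if they differ by a translation and a positive dilation.

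\begin{thm}\label{thm:T}
Let $s\in(0,1)$ and let $\Omega_0,\Omega_1\subset\R^n$ be nonempty bounded open sets.

Then,
\begin{equation}\label{BMT}
\T(\Omega_0+\Omega_1)^{\frac1{n+2s}}\ge\T(\Omega_0)^{\frac1{n+2s}}+\T(\Omega_1)^{\frac1{n+2s}}.
\end{equation}
If equality holds, then $\Omega_0$ and $\Omega_1$ agree, up to sets of measure zero, with homothetic convex sets.
\end{thm}

Next, consider the fractional perimeter (see~\cite{Lud14} for the anisotropic version) and the Riesz energy
\[
P_s(\Omega):=\int_\Omega\int_{\R^n\setminus\Omega}k(x-y)\dd y\dd x,\qquad
\mathcal R_s(\Omega):=\int_\Omega\int_\Omega a\Big(\frac{x-y}{|x-y|}\Big)\frac{\dd y\dd x}{|x-y|^{n-2s}},
\]
defined for $s\in(0,1/2)$ and for $s>0$ respectively. By a \emph{convex domain} we mean a nonempty bounded open convex set.

\begin{thm}\label{thm:P}
Let $\Omega_0,\Omega_1\subset\R^n$ be convex domains.

Then,
\begin{align}
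P_s(\Omega_0+\Omega_1)^{\frac1{n-2s}}&\ge P_s(\Omega_0)^{\frac1{n-2s}}+P_s(\Omega_1)^{\frac1{n-2s}}&&\text{for all }s\in(0,1/2),\label{BMP}\\
\mathcal R_s(\Omega_0+\Omega_1)^{\frac1{n+2s}}&\ge\mathcal R_s(\Omega_0)^{\frac1{n+2s}}+\mathcal R_s(\Omega_1)^{\frac1{n+2s}}&&\text{for all }s\in(0,1].\label{BMR}
\end{align}
In each case, equality holds if and only if $\Omega_0$ and $\Omega_1$ are homothetic.
\end{thm}

The range in~\eqref{BMR} is sharp for general kernels, see Proposition~\ref{prop:box}. For the parallel sets $G+B_R$ studied in~\cite{DPTV24}, with $G$ convex, the two theorems say that $\T(G+B_R)^{1/(n+2s)}$ and $P_s(G+B_R)^{1/(n-2s)}$ are strictly concave in~$R$ unless $G$ is a ball.

\subsection{The overdetermined problem and its stability exponent}
Let $\Omega$ be a smooth convex domain with outer normal~$\nu$ and Gauss curvature~$\mathcal K>0$, and let $\delta$ be the distance to~$\partial\Omega$. Given a positive function~$f$ on~$\Sph$, we add to~\eqref{torsion}, with $L=(-\Delta)^s$, the condition
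\begin{equation}\label{over}
\Gamma(1+s)^2\Big(\frac{u}{\delta^s}\Big)^2=f(\nu)\,\mathcal K\qquad\text{on }\partial\Omega.
\end{equation}
This is the nonlocal counterpart of the problem in~\cite{CF10}.

Condition~\eqref{over} has a weak form that makes sense for every~$L$ and every convex domain. We show in Proposition~\ref{prop:var} that there is a finite measure~$\mu_\Omega$ on~$\Sph$, the \emph{torsion measure}, such that
\[
\frac{d}{dt}\Big|_{t=0^+}\T(\Omega+t\Omega')=\int_{\Sph}h_{\Omega'}\dd\mu_\Omega
\]
for all convex domains~$\Omega'$, where $h_{\Omega'}(\nu):=\sup_{x\in\Omega'}x\cdot\nu$ is the support function. In the smooth case, \eqref{over} is equivalent to $\mu_\Omega=f\,\Haus$, see Lemma~\ref{lem:had}.

We call a finite Borel measure~$\mu$ on~$\Sph$ \emph{admissible} if $\int\nu\dd\mu(\nu)=0$ and $\mu$ is not concentrated on a great subsphere. Every torsion measure is admissible.

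\begin{thm}\label{thm:M}
Let $s\in(0,1)$. For every admissible measure~$\mu$ there is a convex domain~$\Omega$ with $\mu_\Omega=\mu$, and it is unique up to translations.

Moreover, let $\varepsilon\in(0,1/2]$ and let $\Omega_0,\Omega_1$ be convex domains such that
\begin{equation}\label{close}
(1-\varepsilon)\mu_{\Omega_0}\le\mu_{\Omega_1}\le(1+\varepsilon)\mu_{\Omega_0}.
\end{equation}

Then,
\begin{equation}\label{stab}
\inf_{y\in\R^n}\int_{\Sph}|h_{\Omega_1+y}-h_{\Omega_0}|\dd\mu_{\Omega_0}\le C\varepsilon .
\end{equation}
The constant $C$ depends only on $n$, $s$, $a$, and the diameter and inradius of~$\Omega_0$.
\end{thm}

No regularity is assumed of either domain. If $\Omega_0$ solves~\eqref{over} with $f$ bounded below, then \eqref{stab} controls the usual $L^1$ distance between the support functions. The exponent of~$\varepsilon$ is optimal, as the ellipsoids of~\cite{DPTV24} show (Proposition~\ref{prop:ell}).

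Theorem~\ref{thm:P} has a similar consequence for the nonlocal mean curvature
\[
H_s(x):=\PV\int_{\R^n}\frac{\chi_{\R^n\setminus\Omega}(y)-\chi_\Omega(y)}{|x-y|^{n+2s}}\dd y,\qquad x\in\partial\Omega.
\]
For $q>0$, the $q$-th chord integral of a convex domain is the integral, over all lines, of the $q$-th power of the chord length. It is proved in~\cite{LXYZ24} that its first variation under Minkowski addition is given by a measure on~$\Sph$, the \emph{$q$-th chord measure}, and that every admissible measure arises in this way. For $q=1-2s\in(0,1)$, the chord measure is a fixed multiple of the push-forward of $H_s\,\Haus|_{\partial\Omega}$ by the Gauss map.

\begin{cor}\label{cor:chord}
Let $q\in(0,3]$. Then, two convex domains with the same $q$-th chord measure are translates of each other.

Moreover, for $s\in(0,1/2)$ and $a\equiv1$, balls are the only minimizers of $\int_{\partial\Omega}H_s\dd\Haus$ among convex domains with prescribed~$P_s(\Omega)$.
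\end{cor}

Condition~\eqref{over} differs from the parallel surface condition, and Theorem~\ref{thm:M} makes no claim about the exponent for that problem. We also do not treat the first eigenvalue or the Riesz capacity.

\subsection{Discussion of the method}
The classical proof of~\eqref{BMT} for the Laplacian uses the concavity of~$\sqrt{u_\Omega}$, jointly in the point and in the domain. We do not know whether $u_\Omega^{1/(2s)}$ is concave when $s>1/2$, and we avoid this question by taking a square root of the \emph{operator}. If $L_\Omega$ is the Dirichlet realization of~$L$, then $\T(\Omega)=\|L_\Omega^{-1/2}1\|_{L^2}^2$. The function $L_\Omega^{-1/2}1$ is homogeneous of degree $s<1$, and its joint concavity can be read off from the scaling of the underlying stable process.

The perimeter requires another idea. It is an integral over directions of functionals that each satisfy the Brunn--Minkowski inequality, but that inequality is not preserved under sums. A Helly-type argument shows that only sums over \emph{two} directions need to be considered. Two directions span a plane, so the problem reduces by slicing to a computation for polygons. The passage from pairs to families is a quadratic instance of the principle of Chudnovsky and Seymour~\cite{CS07} that pairwise compatible real-rooted polynomials have a common interlacer.

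The deduction of existence and uniqueness from a first variation formula and a Brunn--Minkowski inequality follows the classical scheme, as in~\cite{Sch14,CJL96,CF10}.

\subsection{Organization of paper}
Section~\ref{sec:pre} collects the known results that we use. In Section~\ref{sec:exit} we prove Theorem~\ref{thm:T} and a quantitative comparison principle. Theorem~\ref{thm:M} is proved in Section~\ref{sec:stab}, and Theorem~\ref{thm:P} and Corollary~\ref{cor:chord} in Section~\ref{sec:chord}. Section~\ref{sec:ex} contains the examples showing sharpness.

\section{Preliminaries and notation}\label{sec:pre}

Given sets $\Omega_0,\Omega_1$ and $t\in[0,1]$, we write $\Omega_t:=(1-t)\Omega_0+t\Omega_1$. Similarly, $x_t:=(1-t)x_0+tx_1$ for points.

The \emph{Pr\'ekopa--Leindler inequality} states that if $t\in(0,1)$ and $f_0,f_1,f\ge0$ are integrable functions on~$\R^m$ with $f(x_t)\ge f_0(x_0)^{1-t}f_1(x_1)^t$ for all $x_0,x_1$, then
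\begin{equation}\label{PL}
\int f\ge\Big(\int f_0\Big)^{1-t}\Big(\int f_1\Big)^t.
\end{equation}
By a theorem of Dubuc~\cite{Dub77}, if in addition $\int f_0=\int f_1=\int f>0$, then $f_0$, $f_1$ and~$f$ agree almost everywhere with translates of one log-concave function.

Our reference for convex geometry is~\cite{Sch14}. The surface area measure~$S_\Omega$ of a convex domain is the push-forward of $\Haus|_{\partial\Omega}$ by the Gauss map. It is admissible. For $g\in C(\Sph)$, let
\[
W[g]:=\{x\in\R^n\text{ s.t. }x\cdot\nu<g(\nu)\text{ for all }\nu\in\Sph\}.
\]
This set is either empty or a convex domain, and $W[h_\Omega]=\Omega$. If $W[g]\ne\varnothing$, Alexandrov's variational lemma \cite[Lemma~7.5.3]{Sch14} gives
\begin{equation}\label{alex}
\frac d{dt}\Big|_{t=0}|W[g+t\phi]|=\int_{\Sph}\phi\dd S_{W[g]}\qquad\text{for all }\phi\in C(\Sph).
\end{equation}

We say that a positive set functional~$\F$ has \emph{degree}~$N>1$ if it is translation invariant, nondecreasing under inclusion, and satisfies $\F(\lambda\Omega)=\lambda^N\F(\Omega)$ for $\lambda>0$. On convex domains such a functional is continuous for the Hausdorff distance, as one sees by comparing with dilates. The next two lemmata are standard.

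\begin{lem}\label{lem:hom}
Let $\F$ have degree~$N$, on nonempty bounded open sets or on convex domains. Suppose that $\F(\Omega_t)\ge\F(\Omega_0)^{1-t}\F(\Omega_1)^t$ for all $\Omega_0,\Omega_1$ and $t\in(0,1)$.

Then,
\begin{equation}\label{BMF}
\F(\Omega_0+\Omega_1)^{1/N}\ge\F(\Omega_0)^{1/N}+\F(\Omega_1)^{1/N}.
\end{equation}
If equality holds, then, after dilating $\Omega_0$ and~$\Omega_1$, we have $\F(\Omega_0)=\F(\Omega_1)=\F(\Omega_t)$ for some $t\in(0,1)$.
\end{lem}

\begin{proof}
Let $m_i:=\F(\Omega_i)^{1/N}$ and apply the hypothesis to the sets $\Omega_i/m_i$ with $t=m_1/(m_0+m_1)$.
\end{proof}

\begin{lem}\label{lem:mink}
Let $\F$ have degree~$N$ on convex domains and satisfy~\eqref{BMF}, with equality only for homothetic domains. Suppose that to each~$\Omega$ there corresponds a measure~$m_\Omega$ with
$\frac d{dt}\big|_{t=0^+}\F(\Omega+t\Omega')=\int h_{\Omega'}\dd m_\Omega$ for all~$\Omega'$.

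Then,
\begin{equation}\label{mink}
\int_{\Sph}h_{\Omega_1}\dd m_{\Omega_0}\ge N\F(\Omega_0)^{1-1/N}\F(\Omega_1)^{1/N},
\end{equation}
with equality if and only if the domains are homothetic. Moreover, if $m_{\Omega_0}=m_{\Omega_1}$, then $\Omega_1$ is a translate of~$\Omega_0$.
\end{lem}

\begin{proof}
The function $t\mapsto\F(\Omega_0+t\Omega_1)^{1/N}-\F(\Omega_0)^{1/N}-t\F(\Omega_1)^{1/N}$ is concave and nonnegative on $[0,+\infty)$, and vanishes at~$0$. Its derivative at~$0$ is therefore nonnegative, and is zero only if the function vanishes identically. This gives~\eqref{mink} and its equality case.

If $m_{\Omega_0}=m_{\Omega_1}$, the left-hand side of~\eqref{mink} equals $N\F(\Omega_1)$, so $\F(\Omega_1)\ge\F(\Omega_0)$. By symmetry the two values are equal. Hence equality holds in~\eqref{mink}, and the ratio of homothety is~$1$.
\end{proof}

Finally, we recall the probabilistic description of~\eqref{torsion}. Let $(X_t)_{t\ge0}$ be the symmetric L\'evy process with generator~$-L$, started at~$0$. Its L\'evy measure is $k(z)\dd z$, its paths are right-continuous with left limits, and $(X_{\lambda t})_{t\ge0}$ has the same law as $(\lambda^{1/(2s)}X_t)_{t\ge0}$. For a bounded open set~$\Omega$ and $x\in\R^n$, let
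\[
\tau^x_\Omega:=\inf\{t\ge0\text{ s.t. }x+X_t\notin\Omega\},\qquad
p_\Omega(t,x):=\Prob(\tau_\Omega^x>t),\qquad Q_\Omega(t):=\int_{\R^n}p_\Omega(t,x)\dd x.
\]
Weak solutions of~\eqref{torsion} are taken in the closure of $C_c^\infty(\Omega)$ in~$H^s(\R^n)$. If $L_\Omega$ is the corresponding self-adjoint operator in~$L^2(\Omega)$, then $p_\Omega(t,\cdot)=e^{-tL_\Omega}1$, see~\cite[Section~4.4]{FOT11}. Consequently, $u_\Omega(x)=\E\,\tau_\Omega^x$ and
\begin{equation}\label{semi}
\T(\Omega)=\int_0^\infty Q_\Omega(t)\dd t,\qquad Q_\Omega(t+t')=\int_{\R^n}p_\Omega(t,x)\,p_\Omega(t',x)\dd x.
\end{equation}
If $\diam\Omega\le R$, a jump longer than~$R$ forces an exit from~$\Omega$, so
\begin{equation}\label{decay}
p_\Omega(t,x)\le e^{-bt},\qquad\text{where }b:=\int_{|z|>R}k(z)\dd z>0.
\end{equation}

\section{Concavity and quantitative comparison principles}\label{sec:exit}

This section concerns the function
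\[
w_\Omega(x):=\E\sqrt{\tau^x_\Omega}=\frac12\int_0^\infty t^{-1/2}p_\Omega(t,x)\dd t.
\]
It is bounded by~\eqref{decay}, positive in~$\Omega$, and zero outside~$\Omega$.

\subsection{Concavity and proof of Theorem~\ref{thm:T}}
The two properties of~$w_\Omega$ behind Theorem~\ref{thm:T} are the following.

\begin{prop}\label{prop:w}
Let $\Omega,\Omega_0,\Omega_1$ be bounded open sets.

Then,
\begin{equation}\label{square}
\T(\Omega)=\frac4\pi\int_{\R^n}w_\Omega^2\dd x,
\end{equation}
and, for all $x_0\in\Omega_0$, $x_1\in\Omega_1$ and $t\in(0,1)$,
\begin{equation}\label{conc}
w_{\Omega_t}(x_t)\ge(1-t)\,w_{\Omega_0}(x_0)+t\,w_{\Omega_1}(x_1).
\end{equation}
\end{prop}

For the proof we replace the passage of time by the dilation of a single path. Let $Z$ be the closure of $\{X_t\text{ s.t. }0\le t\le1\}$. This is a random compact set that contains~$0$ and is almost surely not a point.

\begin{lem}\label{lem:scale}
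For every bounded open set~$\Omega$, every $x\in\R^n$ and every $r>0$,
\[
p_\Omega(r^{2s},x)=\Prob(x+rZ\subset\Omega).
\]
\end{lem}

\begin{proof}
Let $\tau_j$ be the exit time of $x+X$ from $\{\dist(\cdot,\R^n\setminus\Omega)>1/j\}$. These times increase to a limit $\tau'\le\tau_\Omega^x<+\infty$. L\'evy processes are quasi-left-continuous, so $X_{\tau_j}\to X_{\tau'}$ almost surely. Hence $x+X_{\tau'}\notin\Omega$, and $\tau'=\tau_\Omega^x$.

It follows that, almost surely, $\tau^x_\Omega>t$ if and only if the closure of $x+X([0,t])$ is contained in~$\Omega$. By scaling, this closure has the law of $x+t^{1/(2s)}Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:w}]
By~\eqref{semi} and the identity $\int_0^\sigma(t(\sigma-t))^{-1/2}\dd t=\pi$,
\[
\int_{\R^n}w_\Omega^2\dd x=\frac14\int_0^\infty\!\!\int_0^\infty\frac{Q_\Omega(t+t')}{\sqrt{tt'}}\dd t\dd t'=\frac\pi4\int_0^\infty Q_\Omega(\sigma)\dd\sigma,
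\]
which is~\eqref{square}.

For $x\in\Omega$, let $A_\Omega(x):=\{r\ge0\text{ s.t. }x+rZ\subset\Omega\}$. This random set contains~$0$ and is relatively open in $[0,+\infty)$. Since $s<1$, we have $r^{s-1}=(1-s)\int_r^\infty\ell^{s-2}\dd\ell$. Thus Lemma~\ref{lem:scale} gives
\begin{equation}\label{wrep}
w_\Omega(x)=\E\int_{A_\Omega(x)}s\,r^{s-1}\dd r=s(1-s)\,\E\int_0^\infty\big|A_\Omega(x)\cap[0,\ell)\big|\,\ell^{s-2}\dd\ell.
\end{equation}
Let $r_i\in A_{\Omega_i}(x_i)$ for $i=0,1$. For every $z\in Z$,
\[
x_t+r_tz=(1-t)(x_0+r_0z)+t(x_1+r_1z)\in\Omega_t,
\]
so $r_t\in A_{\Omega_t}(x_t)$. The sets $A_{\Omega_i}(x_i)\cap[0,\ell)$ are nonempty, so the Brunn--Minkowski inequality on the line yields
\[
\big|A_{\Omega_t}(x_t)\cap[0,\ell)\big|\ge(1-t)\big|A_{\Omega_0}(x_0)\cap[0,\ell)\big|+t\,\big|A_{\Omega_1}(x_1)\cap[0,\ell)\big|.
\]
Inserting this in~\eqref{wrep} proves~\eqref{conc}.
\end{proof}

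\begin{proof}[Proof of Theorem~\ref{thm:T}]
By~\eqref{conc} and the inequality between arithmetic and geometric means, the functions $f_i:=w_{\Omega_i}^2$ and $f:=w_{\Omega_t}^2$ satisfy the hypothesis of~\eqref{PL}. Hence, by~\eqref{square},
\begin{equation}\label{logT}
\T(\Omega_t)\ge\T(\Omega_0)^{1-t}\,\T(\Omega_1)^t.
\end{equation}
Since $\T$ has degree $n+2s$, Lemma~\ref{lem:hom} gives~\eqref{BMT}.

In the case of equality, the same lemma and Dubuc's theorem show that, after dilations, $w_{\Omega_0}^2$ and $w_{\Omega_1}^2$ agree almost everywhere with translates of one log-concave function. Their positivity sets are $\Omega_0$ and~$\Omega_1$, while that of a log-concave function is convex.
\end{proof}

If $\Omega$ is a convex domain and $x\in\Omega$, then $A_\Omega(x)$ is an interval $[0,d_\Omega(x))$. In terms of the random variable $d_\Omega(x)$, Lemma~\ref{lem:scale} gives
\begin{equation}\label{drep}
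w_\Omega(x)=\E\,d_\Omega(x)^s\qquad\text{and}\qquad u_\Omega(x)=\E\,d_\Omega(x)^{2s}.
\end{equation}

\begin{remark}
The proof above shows that $d_\Omega$ is concave. By~\eqref{drep}, $u_\Omega$ is therefore concave when $s\le1/2$. For $n=2$ and $L=(-\Delta)^{1/2}$ this is the theorem of~\cite{Kul17}. We claim no priority for the representation~\eqref{drep}, which is classical for first passage times in one dimension.
\end{remark}

\subsection{A quantitative comparison principle}
The next result says that the value of $w_\Omega-w_D$ at one interior point controls the whole loss of torsional rigidity. It is a weak Harnack inequality in the spirit of~\cite[Proposition~3.1]{DPTV24}, and it uses nonlocality in the same way: any point can be reached by one jump.

\begin{prop}\label{prop:harnack}
Let $D\subset\Omega$ be bounded open sets with $B_\rho(x)\subset\Omega$ and $\diam\Omega\le R$.

Then,
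\[
w_\Omega(x)-w_D(x)\ge c\,\big(\T(\Omega)-\T(D)\big).
\]
The constant $c>0$ depends only on $n$, $s$, $a$, $\rho$ and~$R$.
\end{prop}

\begin{proof}
Let
\[
G(t):=Q_\Omega(t)-Q_D(t)=\int_\Omega\Prob(\tau_D^y\le t<\tau_\Omega^y)\dd y.
\]
By~\eqref{semi} and~\eqref{decay}, $G(2t)=\int\big(p_\Omega(t,y)^2-p_D(t,y)^2\big)\dd y\le2e^{-bt}G(t)$. Hence
\begin{equation}\label{h1}
\T(\Omega)-\T(D)=2\int_0^\infty G(2t)\dd t\le4\int_0^\infty e^{-bt}G(t)\dd t\le C\int_0^\infty\frac{G(t)}{\sqrt{1+t}}\dd t.
\end{equation}

Put $\kappa:=R^{-n-2s}\inf a$, so that $k\ge\kappa\chi_{B_R}$. We may write $X=X'+X''$, where $X'$ and $X''$ are independent L\'evy processes and $X''$ is compound Poisson with L\'evy measure $\kappa\chi_{B_R}\dd z$. The first jump of~$X''$ occurs at an exponential time~$\zeta$. Its value is uniformly distributed in~$B_R$ and independent of $(\zeta,X')$. Since $X'$ is right-continuous at~$0$ and independent of~$\zeta$, the event
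\[
E:=\{\zeta\le1\text{ and }|X'_t|<\rho\text{ for all }t\le\zeta\}
\]
has a positive probability, which depends only on $n$, $s$, $a$, $\rho$ and~$R$.

On~$E$, the process $x+X$ stays in~$\Omega$ before time~$\zeta$. Given $(\zeta,X')$, the point $Y:=x+X_\zeta$ is then uniformly distributed in a ball of radius~$R$ that contains~$\Omega$. Let $\tilde\tau_\Omega$ and $\tilde\tau_D$ be the exit times of the process $(x+X_{\zeta+t})_{t\ge0}$. On $E\cap\{Y\in\Omega\}$ we have $\tau^x_\Omega=\zeta+\tilde\tau_\Omega$ and $\tau_D^x\le\zeta+\tilde\tau_D$, and so
\[
\sqrt{\tau_\Omega^x}-\sqrt{\tau_D^x}\ge\frac12\int_{\tilde\tau_D}^{\tilde\tau_\Omega}\frac{\dd t}{\sqrt{1+t}}.
\]
Outside this event the left-hand side is nonnegative. Taking expectations and using the strong Markov property of $(X',X'')$ at~$\zeta$, we find
\[
w_\Omega(x)-w_D(x)\ge\frac{\Prob(E)}{2|B_R|}\int_0^\infty\frac{G(t)}{\sqrt{1+t}}\dd t.
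\]
Together with~\eqref{h1}, this proves the claim.
\end{proof}

\section{The stability estimate and proof of Theorem~\ref{thm:M}}\label{sec:stab}

In this section $N:=n+2s$.

\subsection{The torsion measure}
We obtain~$\mu_\Omega$ as an average of surface area measures. This requires no boundary regularity theory.

\begin{prop}\label{prop:var}
Let $\Omega$ be a convex domain.

Then, there is an admissible measure~$\mu_\Omega$ such that
\begin{equation}\label{var}
\frac d{dt}\Big|_{t=0}\T\big(W[h_\Omega+t\phi]\big)=\int_{\Sph}\phi\dd\mu_\Omega\qquad\text{for all }\phi\in C(\Sph).
\end{equation}
Moreover, $\mu_{\lambda\Omega+y}=\lambda^{N-1}\mu_\Omega$ for $\lambda>0$ and $y\in\R^n$, and $\int h_\Omega\dd\mu_\Omega=N\T(\Omega)$.
\end{prop}

\begin{proof}
Assume that $0\in\Omega$, and let $h_Z\ge0$ be the support function of~$Z$. The inclusion $x+rZ\subset W[g]$ is equivalent to $x\in W[g-rh_Z]$. Hence, by~\eqref{semi} and Lemma~\ref{lem:scale},
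\begin{equation}\label{Tint}
\T\big(W[h_\Omega+t\phi]\big)=\E\int_0^\infty\big|W[h_\Omega-rh_Z+t\phi]\big|\,2s\,r^{2s-1}\dd r.
\end{equation}
Let $r_*:=\sup_\Omega d_\Omega>0$. We have $r_*\le\diam\Omega/\max_{z\in Z}|z|=(\diam\Omega)\,d_{B_1}(0)$, so $\E\,r_*^{2s}<+\infty$ by~\eqref{drep}.

If $r<r_*$, then $W[h_\Omega-rh_Z]$ is nonempty and~\eqref{alex} applies. On the other hand, $W[h_\Omega+t\phi]\subset(1+C|t|)\Omega$, so the volume in~\eqref{Tint} vanishes when $r\ge(1+C|t|)r_*$. In particular, its derivative at $t=0$ is zero for $r>r_*$.

For every $g\in C(\Sph)$ and $\eta>0$ we have $|W[g]|-|W[g-\eta]|\le\eta\,\Haus(\partial W[g])$, by the coarea formula and the monotonicity of the perimeter on convex sets. Thus, for small~$|t|$, the difference quotients of the volume in~\eqref{Tint} are bounded by $\|\phi\|_\infty\Haus(\partial(2\Omega))\chi_{\{r<2r_*\}}$. Dominated convergence gives~\eqref{var} with
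\[
\mu_\Omega:=\E\int_0^{r_*}S_{W[h_\Omega-rh_Z]}\,2s\,r^{2s-1}\dd r.
\]
This measure is finite, and it is admissible because each surface area measure is. The last two assertions follow from~\eqref{var} and the homogeneity of~$\T$.
\end{proof}

Since $\Omega+t\Omega'=W[h_\Omega+th_{\Omega'}]$, Theorem~\ref{thm:T} and Proposition~\ref{prop:var} show that Lemma~\ref{lem:mink} applies to~$\T$, with $m_\Omega=\mu_\Omega$. The next lemma connects the torsion measure with~\eqref{over}.

\begin{lem}\label{lem:had}
Let $L=(-\Delta)^s$, and let $\Omega$ be a convex domain with $C^\infty$ boundary and Gauss curvature $\mathcal K>0$.

Then, $\mu_\Omega=f\,\Haus$, where $f$ is defined by~\eqref{over} with $u=u_\Omega$.
\end{lem}

\begin{proof}
The Hadamard formula of Djitte, Fall and Weth~\cite{DFW21} states that, for every smooth compactly supported vector field~$V$,
\[
\frac d{dt}\Big|_{t=0}\T\big((\mathrm{id}+tV)(\Omega)\big)=\Gamma(1+s)^2\int_{\partial\Omega}\Big(\frac{u_\Omega}{\delta^s}\Big)^2V\cdot\nu\dd\Haus.
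\]
Let $\phi\in C^\infty(\Sph)$ be extended as a $1$-homogeneous function, and take $V=(\nabla\phi)\circ\nu$ on~$\partial\Omega$. Then $V\cdot\nu=\phi(\nu)$, and $(\mathrm{id}+tV)(\Omega)$ has support function $h_\Omega+t\phi$ for small~$|t|$. We conclude by comparing with~\eqref{var}, since $\mathcal K$ is the Jacobian of the Gauss map.
\end{proof}

\subsection{A quadratic remainder in the Brunn--Minkowski inequality}
For convex domains $\Omega_0,\Omega_1$, we define
\[
e(\Omega_0,\Omega_1):=\inf_y\Big(\T(\Omega_0)-\T\big(\Omega_0\cap(\Omega_1+y)\big)\Big),
\]
where $y$ ranges over the translations for which the intersection is nonempty.

\begin{prop}\label{prop:quant}
Let $\Omega_0,\Omega_1$ be convex domains with $\T(\Omega_0)=\T(\Omega_1)$.

Then,
\[
\T(\Omega_{1/2})\ge\T(\Omega_0)+c\,e(\Omega_0,\Omega_1)^2.
\]
The constant $c>0$ depends only on $n$, $s$, $a$, and the diameter and inradius of~$\Omega_0$.
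\end{prop}

We first sharpen~\eqref{conc}.

\begin{lem}\label{lem:gain}
Let $\Omega_0,\Omega_1$ be convex domains and $x_i\in\Omega_i$. Set $w_i:=w_{\Omega_i}(x_i)$ and $D:=\Omega_0\cap(\Omega_1+x_0-x_1)$.

Then, for some $c>0$ depending only on~$s$,
\[
w_{\Omega_{1/2}}(x_{1/2})^2\ge w_0w_1\bigg(1+c\,\frac{(w_0-w_D(x_0))^2}{w_0^2}\bigg).
\]
\end{lem}

\begin{proof}
There is $c_s>0$ such that
\begin{equation}\label{elem}
\Big(\frac{\alpha+\beta}2\Big)^s\ge\frac{\alpha^s+\beta^s}2+c_s\frac{(\alpha^s-\beta^s)^2}{\alpha^s+\beta^s}\qquad\text{for all }\alpha,\beta>0.
\end{equation}
Indeed, by homogeneity we may take $\alpha^s=1+y$ and $\beta^s=1-y$. The left-hand side is then a continuous function of $y\in[-1,1]$ that exceeds~$1$ for $y\ne0$ and equals $1+\frac{1-s}{2s}y^2+o(y^2)$ as $y\to0$.

Let $d_i:=d_{\Omega_i}(x_i)$ and $m:=\E|d_0^s-d_1^s|$. The proof of Proposition~\ref{prop:w} shows that $d_{\Omega_{1/2}}(x_{1/2})\ge(d_0+d_1)/2$. By~\eqref{drep}, \eqref{elem} and the Cauchy--Schwarz inequality,
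\[
w_{\Omega_{1/2}}(x_{1/2})\ge\frac{w_0+w_1}2+\frac{c_s\,m^2}{w_0+w_1}\ge\sqrt{w_0w_1}\,\Big(1+\frac{2c_s\,m^2}{(w_0+w_1)^2}\Big).
\]
Since $d_D(x_0)=\min\{d_0,d_1\}$, the number $m_+:=w_0-w_D(x_0)$ equals $\E(d_0^s-d_1^s)_+$. Hence $0\le m_+\le\min\{m,w_0\}$. Also $w_1\le w_0+m$, and therefore
\[
\frac m{w_0+w_1}\ge\frac m{2w_0+m}\ge\frac{m_+}{2w_0+m_+}\ge\frac{m_+}{3w_0}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quant}]
We follow McCann's proof of~\eqref{PL} by optimal transport, keeping the gain from Lemma~\ref{lem:gain}. By~\eqref{square}, the densities $w_{\Omega_0}^2$ and $w_{\Omega_1}^2$ have the same mass. Let $S$ be the gradient of a convex function that transports the first to the second, and let $DS\ge0$ be its almost everywhere defined derivative. By~\cite[Section~4]{McC97}, for almost every $x\in\Omega_0$ we have $S(x)\in\Omega_1$ and $w_{\Omega_0}(x)^2=w_{\Omega_1}(S(x))^2\det DS(x)$. Hence
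\[
\det\frac{I+DS(x)}2\ge\sqrt{\det DS(x)}=\frac{w_{\Omega_0}(x)}{w_{\Omega_1}(S(x))}.
\]
The map $x\mapsto(x+S(x))/2$ is injective. Setting $D_x:=\Omega_0\cap(\Omega_1+x-S(x))$, the area formula and Lemma~\ref{lem:gain} give
\begin{align*}
\int_{\R^n}w_{\Omega_{1/2}}^2\dd x&\ge\int_{\Omega_0}w_{\Omega_{1/2}}\Big(\frac{x+S(x)}2\Big)^2\det\frac{I+DS(x)}2\dd x\\
&\ge\int_{\Omega_0}w_{\Omega_0}^2\dd x+c\int_{\Omega_0}\big(w_{\Omega_0}(x)-w_{D_x}(x)\big)^2\dd x.
\end{align*}
Let $B_{2\rho}(\bar x)$ be a largest ball in~$\Omega_0$. For almost every $x\in B_\rho(\bar x)$, Proposition~\ref{prop:harnack} yields $w_{\Omega_0}(x)-w_{D_x}(x)\ge c\,e(\Omega_0,\Omega_1)$. The claim now follows from~\eqref{square}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:M}}
Uniqueness is given by Lemma~\ref{lem:mink}, so it remains to prove existence and~\eqref{stab}.

\begin{proof}[Proof of existence]
Let $\mu$ be admissible. The quantity $\int h_\Omega\dd\mu$ is translation invariant. It is at least $c\diam\Omega$, because
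\[
\int_{\Sph}(\theta\cdot\nu)_+\dd\mu(\nu)=\frac12\int_{\Sph}|\theta\cdot\nu|\dd\mu(\nu)\ge c>0\qquad\text{for all }\theta\in\Sph.
\]
We maximize $\T$ among convex domains with $\int h_\Omega\dd\mu=1$. After translations, a maximizing sequence lies in a fixed ball, so a subsequence converges in the Hausdorff distance. By~\eqref{decay} we have $\T(\Omega)\le|\Omega|/b$ along the sequence, so the limit has nonempty interior. This interior is a maximizer, which we call~$\Omega$.

For $\phi\in C(\Sph)$ and small~$|t|$, the support function of $W[h_\Omega+t\phi]$ is at most $h_\Omega+t\phi$. By maximality and homogeneity,
\[
\T\big(W[h_\Omega+t\phi]\big)\le\T(\Omega)\Big(1+t\int_{\Sph}\phi\dd\mu\Big)^N,
\]
with equality at $t=0$. Differentiating and using~\eqref{var}, we get $\mu_\Omega=N\T(\Omega)\,\mu$. A dilate of~$\Omega$ therefore has torsion measure~$\mu$.
\end{proof}

\begin{proof}[Proof of~\eqref{stab}]
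Assume that both domains contain the origin, and write $h_i$, $\mu_i$, $\T_i$ for $h_{\Omega_i}$, $\mu_{\Omega_i}$, $\T(\Omega_i)$. Note that $\T_0$ is bounded above and below in terms of the quantities on which $C$ may depend.

Let $\lambda:=(\T_1/\T_0)^{1/N}$. By~\eqref{close} and~\eqref{mink},
\begin{align*}
N\T_0\lambda^N=\int h_1\dd\mu_1&\ge(1-\varepsilon)\int h_1\dd\mu_0\ge(1-\varepsilon)N\T_0\lambda,\\
(1+\varepsilon)N\T_0&\ge\int h_0\dd\mu_1\ge N\T_0\lambda^{N-1}.
\end{align*}
Since $N-1>1$, it follows that $|\lambda-1|\le\varepsilon$.

Let $\tilde\Omega:=\lambda^{-1}\Omega_1$, so that $\T(\tilde\Omega)=\T_0$. Let $\tilde h_y$ be the support function of $\tilde\Omega+y$, and set
\[
e:=e(\Omega_0,\tilde\Omega),\qquad\Delta:=\int(\tilde h_y-h_0)\dd\mu_0,\qquad J:=\inf_{y\in\R^n}\int|\tilde h_y-h_0|\dd\mu_0.
\]
The number~$\Delta$ does not depend on~$y$, because $\mu_0$ is admissible. We prove three inequalities between these quantities.

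First, $t\mapsto\log\T((1-t)\Omega_0+t\tilde\Omega)$ is concave by~\eqref{logT}, and its derivative at~$0$ is $\Delta/\T_0$ by~\eqref{var}. Proposition~\ref{prop:quant} and the bound $e\le\T_0$ then give
\begin{equation}\label{s1}
\Delta\ge2\T_0\log\Big(1+\frac{c\,e^2}{\T_0}\Big)\ge c'e^2.
\end{equation}

Second, $\mu_1$ is a positive multiple of~$\mu_{\tilde\Omega}$, so \eqref{mink} gives $\int(h_0-\tilde h_y)\dd\mu_1\ge0$. Hence $\Delta\le\int(\tilde h_y-h_0)\dd(\mu_0-\mu_1)$ for every~$y$, and \eqref{close} implies
\begin{equation}\label{s2}
\Delta\le\varepsilon J.
\end{equation}

Third, suppose that $D:=\Omega_0\cap(\tilde\Omega+y)$ is nonempty. Then $h_D\le\min\{h_0,\tilde h_y\}$. By~\eqref{mink} and $\T(D)\le\T_0$,
\[
\int(h_0-\tilde h_y)_+\dd\mu_0\le\int(h_0-h_D)\dd\mu_0\le N\T_0-N\T_0^{1-1/N}\T(D)^{1/N}\le N\big(\T_0-\T(D)\big).
\]
Since $|\tilde h_y-h_0|=(\tilde h_y-h_0)+2(h_0-\tilde h_y)_+$, we obtain
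\begin{equation}\label{s3}
J\le\Delta+2Ne.
\end{equation}

Combining \eqref{s1}, \eqref{s2} and~\eqref{s3}, we find $J\le\varepsilon J+C\sqrt{\varepsilon J}$. As $\varepsilon\le1/2$, this gives $J\le4C^2\varepsilon$. Finally, $\lambda\tilde h_y$ is the support function of $\Omega_1+\lambda y$, and
\[
\inf_{y\in\R^n}\int|\lambda\tilde h_y-h_0|\dd\mu_0\le\lambda J+|\lambda-1|\,N\T_0.
\]
This proves~\eqref{stab}.
\end{proof}

\section{Chord integrals and proof of Theorem~\ref{thm:P}}\label{sec:chord}

For $q>0$, $\theta\in\Sph$ and a convex domain~$\Omega$, let
\[
F_\theta(\Omega):=\int_{\theta^\perp}\ell_{\theta,\Omega}(y)^q\dd y,\qquad\text{where }\ell_{\theta,\Omega}(y):=\mathcal H^1\big(\Omega\cap(y+\R\theta)\big),
\]
and
\[
I_q(\Omega):=\int_{\Sph}a(\theta)F_\theta(\Omega)\dd\Haus(\theta).
\]
These functionals have degree $n+q-1$. In particular $F_\theta(\Omega)$ is continuous in~$\Omega$, and hence, by rotating~$\Omega$, in~$\theta$. Using polar coordinates in the inner integrals and then integrating along each chord, we get
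\begin{equation}\label{polar}
P_s=\frac{I_{1-2s}}{2s(1-2s)}\qquad\text{and}\qquad\mathcal R_s=\frac{I_{1+2s}}{2s(1+2s)}.
\end{equation}

For a single direction, the Minkowski combination of two parallel chords lies in a chord of~$\Omega_t$, so
\begin{equation}\label{chordconc}
\ell_{\theta,\Omega_t}(y_t)\ge\ell_{\theta,\Omega_0}(y_0)^{1-t}\,\ell_{\theta,\Omega_1}(y_1)^t.
\end{equation}
By~\eqref{PL}, the function $t\mapsto F_\theta(\Omega_t)$ is log-concave. To integrate in~$\theta$ we need a linear form of this property that is common to all directions.

\begin{prop}\label{prop:common}
Let $q\in(0,3]$ and let $\Omega_0,\Omega_1$ be convex domains.

Then, there exists $\lambda>0$ such that
\begin{equation}\label{common}
2F_\theta(\Omega_{1/2})\ge\lambda F_\theta(\Omega_0)+\lambda^{-1}F_\theta(\Omega_1)\qquad\text{for all }\theta\in\Sph.
\end{equation}
\end{prop}

The proof relies on two lemmata, which treat sums over two directions, first in the plane and then in general.

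\begin{lem}\label{lem:plane}
Let $n=2$, $q\in(0,3]$ and $G:=\alpha_1F_{\theta_1}+\alpha_2F_{\theta_2}$, with $\alpha_1,\alpha_2>0$.

Then, $t\mapsto G(\Omega_t)$ is log-concave on $[0,1]$ for all convex domains $\Omega_0,\Omega_1$.
\end{lem}

\begin{proof}
By continuity we may assume that $\Omega_0$ and $\Omega_1$ are polygons, that no two of all their edges are parallel, and that no edge is parallel to $\theta_1$ or~$\theta_2$. For $t\in(0,1)$, the polygon~$\Omega_t$ then has fixed edge directions with the same properties, and its vertices are affine functions of~$t$. Its area $A(t)$ is a polynomial. We set
\[
\beta(t):=\frac{A'(t)}{2A(t)}.
\]

\emph{Step 1: a formula for one direction.} Fix $\theta\in\{\theta_1,\theta_2\}$, write $F(t):=F_\theta(\Omega_t)$, and project the vertices of~$\Omega_t$ onto the line~$\theta^\perp$. Remove the finitely many values of~$t$ at which two projections coincide without coinciding identically. On each remaining interval, the distinct projections $y_0(t)<\dots<y_{m+1}(t)$ are affine in~$t$.

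The function $\ell_{\theta,\Omega_t}$ is concave and piecewise affine on $[y_0,y_{m+1}]$, and vanishes continuously at both ends. Its slope~$p_i$ on $(y_i,y_{i+1})$ is the difference of the slopes of two edges, so it is nonzero and independent of~$t$. Moreover $p_0>\dots>p_m$ and $p_0>0>p_m$. The values $b_i(t):=\ell_{\theta,\Omega_t}(y_i(t))$, for $1\le i\le m$, are therefore positive and affine in~$t$. Integrating piece by piece, we find
\begin{equation}\label{poly}
F=\frac1{q+1}\sum_{i=1}^mc_i\,b_i^{q+1}\qquad\text{and}\qquad A=\frac12\sum_{i=1}^mc_i\,b_i^2,\qquad\text{where }c_i:=\frac1{p_{i-1}}-\frac1{p_i}.
\end{equation}
Let $j$ be the index with $p_{j-1}>0>p_j$. Then $b_j=\max_ib_i$, $c_j>0$, and $c_i<0$ for $i\ne j$. Since $\sum_ic_i=1/p_0-1/p_m>0$, we also have
\begin{equation}\label{dom}
\sum_{i\ne j}|c_i|<c_j.
\end{equation}

\emph{Step 2: a linear differential inequality.} Let $\eta_i:=b_i'-\beta b_i$. By~\eqref{poly},
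\[
\sum_ic_ib_i\eta_i=A'-2\beta A=0.
\]
By the Cauchy--Schwarz inequality, \eqref{dom} and the assumption $q\le3$,
\begin{align*}
(c_jb_j\eta_j)^2=\Big(\sum_{i\ne j}|c_i|b_i\eta_i\Big)^2&\le\Big(\sum_{i\ne j}|c_i|b_i^{3-q}\Big)\Big(\sum_{i\ne j}|c_i|b_i^{q-1}\eta_i^2\Big)\\
&\le c_jb_j^{3-q}\sum_{i\ne j}|c_i|b_i^{q-1}\eta_i^2.
\end{align*}
In other words, $\sum_ic_ib_i^{q-1}\eta_i^2\le0$. Expanding the squares and using~\eqref{poly}, this becomes
\begin{equation}\label{linear}
\frac1qF''-2\beta F'+(q+1)\beta^2F\le0.
\end{equation}

\emph{Step 3: conclusion.} Inequality~\eqref{linear} is linear in~$F$, and $\beta$ does not depend on~$\theta$. Hence it also holds for $g(t):=G(\Omega_t)$, outside a finite set. There we have
\[
\frac1qg''\le2\beta g'-(q+1)\beta^2g\le\frac{(g')^2}{(q+1)g},
\]
and in particular $(\log g)''\le0$. At the exceptional points the derivative of each $F_{\theta_i}(\Omega_t)$ can only jump downwards, since these functions are log-concave. The same is then true of~$g'$ and of $(\log g)'$. Thus $\log g$ is concave.
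\end{proof}

\begin{lem}\label{lem:two}
Let $n\ge2$, $q\in(0,3]$ and $G:=\alpha_1F_{\theta_1}+\alpha_2F_{\theta_2}$, with $\alpha_1,\alpha_2>0$.

Then, $G(\Omega_{1/2})^2\ge G(\Omega_0)\,G(\Omega_1)$ for all convex domains $\Omega_0,\Omega_1$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:plane} we may assume $n\ge3$. Let $\Pi$ be a two-dimensional subspace containing $\theta_1$ and~$\theta_2$. For $z\in\Pi^\perp$ put $\Omega^z:=(\Omega-z)\cap\Pi$. Let $G_\Pi$ be the planar functional with the same directions and coefficients, with $G_\Pi(\varnothing):=0$. By Fubini's theorem,
\[
G(\Omega)=\int_{\Pi^\perp}G_\Pi(\Omega^z)\dd z.
\]
If $\Omega_0^{z_0}$ and $\Omega_1^{z_1}$ are nonempty, then $\Omega_{1/2}^{z_{1/2}}$ contains $\frac12(\Omega_0^{z_0}+\Omega_1^{z_1})$. By monotonicity and Lemma~\ref{lem:plane},
\[
G_\Pi\big(\Omega_{1/2}^{z_{1/2}}\big)^2\ge G_\Pi(\Omega_0^{z_0})\,G_\Pi(\Omega_1^{z_1})\qquad\text{for all }z_0,z_1\in\Pi^\perp.
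\]
The claim follows from~\eqref{PL} in~$\Pi^\perp$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:common}]
Consider the quadratic polynomials
\[
\pi_\theta(\lambda):=F_\theta(\Omega_0)\,\lambda^2-2F_\theta(\Omega_{1/2})\,\lambda+F_\theta(\Omega_1).
\]
By Lemma~\ref{lem:two}, every positive combination of two of them has a real root. In particular, each set $J_\theta:=\{\pi_\theta\le0\}$ is a nonempty compact interval in $(0,+\infty)$.

Suppose that $J_{\theta_1}$ lies strictly to the left of~$J_{\theta_2}$, and pick $\lambda_0$ strictly between them. Both polynomials are positive at~$\lambda_0$, and $\pi_{\theta_1}'(\lambda_0)>0>\pi_{\theta_2}'(\lambda_0)$. Some positive combination of them is therefore positive and stationary at~$\lambda_0$. Being convex, it has no real root, which is a contradiction.

Thus the intervals~$J_\theta$ meet pairwise. The number $\lambda:=\sup_\theta\min J_\theta$ belongs to all of them, and this is~\eqref{common}.
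\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
By~\eqref{polar}, it suffices to show that, for $q\in(0,3]$, the functional~$I_q$ satisfies~\eqref{BMF} with equality only for homothetic domains. Integrating~\eqref{common} gives
\begin{equation}\label{Iq}
2I_q(\Omega_{1/2})\ge\lambda I_q(\Omega_0)+\lambda^{-1}I_q(\Omega_1)\ge2\sqrt{I_q(\Omega_0)I_q(\Omega_1)}.
\end{equation}
This holds for every pair of convex domains, so the continuous function $t\mapsto\log I_q(\Omega_t)$ is concave. Lemma~\ref{lem:hom} yields~\eqref{BMF}.

Suppose that equality holds. By Lemma~\ref{lem:hom} and concavity, we may assume that $I_q(\Omega_0)=I_q(\Omega_1)=I_q(\Omega_{1/2})$. Then \eqref{Iq} forces $\lambda=1$. Since $a>0$, equality holds in~\eqref{common} for almost every~$\theta$, and by continuity for every~$\theta$.

The continuous function $\theta\mapsto F_\theta(\Omega_0)-F_\theta(\Omega_1)$ has zero integral against~$a$, so it vanishes at some~$\theta$. For this direction,
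\[
F_\theta(\Omega_0)=F_\theta(\Omega_1)=F_\theta(\Omega_{1/2}).
\]
By~\eqref{chordconc} and Dubuc's theorem, the chord length functions of the three domains in the direction~$\theta$ are translates of each other almost everywhere. Integrating them gives $|\Omega_0|=|\Omega_1|=|\Omega_{1/2}|$. By the equality case of the classical Brunn--Minkowski inequality, $\Omega_1$ is a translate of~$\Omega_0$.

Conversely, homothetic convex domains give equality by homogeneity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chord}]
For $a\equiv1$, $I_q$ is a multiple of the $q$-th chord integral. By the preceding proof and the first variation formula of~\cite{LXYZ24}, Lemma~\ref{lem:mink} applies to it, with $m_\Omega$ a fixed multiple of the chord measure. This gives the first claim. The second is~\eqref{mink} with $q=1-2s$ and $\Omega_1=B_1$.
\end{proof}

\begin{remark}
For $a\equiv1$ there is another route to~\eqref{BMR}. Sadovsky and Zhang~\cite{SZ25} proved the Brunn--Minkowski inequality for the measure $|z|^{2s-n}\dd z$, with $0<2s\le n$, among origin-symmetric convex bodies. One can apply it to the superlevel sets of $z\mapsto|\Omega\cap(\Omega+z)|$. That route covers neither anisotropic kernels nor the perimeter.
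\end{remark}

\section{The exponents for families of ellipsoids and boxes}\label{sec:ex}

We first test~\eqref{stab} on the ellipsoids used in~\cite[Section~7]{DPTV24}.

\begin{prop}\label{prop:ell}
Let $L=(-\Delta)^s$ and, for $\varepsilon\in(0,1)$,
\[
E_\varepsilon:=\Big\{x\in\R^n\text{ s.t. }\frac{x_1^2}{(1+\varepsilon)^2}+x_2^2+\dots+x_n^2<1\Big\}.
\]

Then, for some $C,c>0$ depending only on $n$ and~$s$,
\[
(1-C\varepsilon)\mu_{B_1}\le\mu_{E_\varepsilon}\le(1+C\varepsilon)\mu_{B_1}
\qquad\text{and}\qquad
\inf_{y\in\R^n}\int_{\Sph}|h_{E_\varepsilon+y}-1|\dd\mu_{B_1}\ge c\,\varepsilon.
\]
In particular, the exponent~$1$ in~\eqref{stab} cannot be increased.
\end{prop}

\begin{proof}
The support function of~$E_\varepsilon$ is $h(\nu)=(1+(2\varepsilon+\varepsilon^2)\nu_1^2)^{1/2}$. By~\cite{AJS21}, its torsion function is a multiple of $\big(1-(1+\varepsilon)^{-2}x_1^2-x_2^2-\dots-x_n^2\big)_+^s$. At the boundary point with normal~$\nu$, the quotient $u/\delta^s$ is therefore proportional to $h(\nu)^{-s}$, while the Gauss curvature is proportional to $h(\nu)^{n+1}$. By Lemma~\ref{lem:had},
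\[
\mu_{E_\varepsilon}=\gamma_\varepsilon\,h^{-n-1-2s}\,\Haus,
\]
where the constant~$\gamma_\varepsilon$ is fixed by $\int h\dd\mu_{E_\varepsilon}=(n+2s)\T(E_\varepsilon)$. Since $B_1\subset E_\varepsilon\subset B_{1+\varepsilon}$, both $h$ and $\T(E_\varepsilon)/\T(B_1)$ equal $1+O(\varepsilon)$. The first claim follows.

The function $h-1$ is even and satisfies $h-1\ge\varepsilon\nu_1^2$. Adding the odd function $y\cdot\nu$ cannot decrease its $L^1$ norm, which gives the second claim.
\end{proof}

Finally, boxes show that the restriction $q\le3$ in Lemma~\ref{lem:plane} is necessary.

\begin{prop}\label{prop:box}
Let $n\ge2$ and $s>1$.

Then, there is a smooth positive even function~$a$ for which~\eqref{BMR} fails.
\end{prop}

\begin{proof}
Let $q:=1+2s$ and $K_t:=(0,1+t)\times(0,1-t)\times(0,1)^{n-2}$, so that $K_0=\frac12(K_t+K_{-t})$. We have
\begin{align*}
F_{e_1}(K_t)+F_{e_2}(K_t)&=(1-t^2)\big((1+t)^{2s}+(1-t)^{2s}\big)\\
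&=2+2(2s+1)(s-1)\,t^2+O(t^4).
\end{align*}
Fix a small $t>0$ for which this even function exceeds~$2$. Let $a$ be smooth, positive and even, with $a\,\Haus$ weakly close to the sum of the Dirac masses at $\pm e_1$ and~$\pm e_2$. By~\eqref{polar} and the continuity of~$F_\theta$ in~$\theta$, we get $\mathcal R_s(K_{\pm t})>\mathcal R_s(K_0)$. This contradicts~\eqref{BMR} for the pair $K_t/2$ and $K_{-t}/2$.
\end{proof}

\end{document}
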